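\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\lda}{\lambda}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dX}{\,\mathrm{d}X_\sigma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{\textbf{Blow up rates at isolated singularities of fractional semi-linear equations for all supercritical exponents}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonnegative solutions of $(-\Delta)^\sigma u=K(x)u^p$ with an isolated singularity, where $\sigma\in(0,1]$, $K$ is positive and Lipschitz, and $p>\frac{n+2\sigma}{n-2\sigma}$ is arbitrary. No growth or energy assumption is made. We prove that the singularity is removable or the $L^{p+1}$ means of $u$ blow up exactly like $|x|^{-2\sigma/(p-1)}$. The lower bound holds pointwise unless $p$ is the Sobolev exponent of a lower dimension, and we find the range of $L^q$ means for which the upper bound holds. Examples show that these statements are optimal for the associated integral equation with Lipschitz data. The critical case with constant $K$ is due to Caffarelli, Jin, Sire and Xiong.
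\end{abstract}

\section{Introduction}

This paper concerns the behavior near the origin of nonnegative solutions of
\be\label{eq:main}
(-\Delta)^\sigma u=K(x)u^p\quad\mbox{in }B_2\setminus\{0\}\subset\R^n,
\ee
where $n\ge2$, $0<\sigma\le1$, $n>2\sigma$, and $K$ is a positive Lipschitz function. Throughout,
\[
\beta=\frac{2\sigma}{p-1},\qquad m=n-2\sigma-2\beta=n-\beta(p+1).
\]
Thus $|x|^{-\beta}$ is the scale invariant rate, and $\int_{B_r}u^{p+1}$ scales like $r^m$.

For $\sigma<1$, $K\equiv1$ and $p=\frac{n+2\sigma}{n-2\sigma}$, Caffarelli, Jin, Sire and Xiong \cite{CJSX} proved that either the singularity is removable or
\be\label{eq:cjsx}
c_1|x|^{-\beta}\le u(x)\le c_2|x|^{-\beta},
\ee
and that $u$ is asymptotically radial. The case $\sigma=1$ is due to Caffarelli, Gidas and Spruck \cite{CGS}, and higher orders to Jin and Xiong \cite{JX}. The global singular solutions at the critical exponent were recently classified by Jin, Liao and Xiong for $\sigma<1$, and then for all orders; see \cite{JLiX,ADK} and the references there. For $\frac n{n-2\sigma}<p<\frac{n+2\sigma}{n-2\sigma}$, the bounds \eqref{eq:cjsx} were obtained by Gidas and Spruck \cite{GS} when $\sigma=1$, and by Yang and Zou \cite{YZ} when $\sigma<1$.

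For $p>\frac{n+2\sigma}{n-2\sigma}$, that is $m>0$, the Kelvin transform has the wrong sign and there is no Liouville theorem. The results known to us start from an a priori bound. Bidaut-V\'eron and V\'eron \cite{BVV} assume the upper bound in \eqref{eq:cjsx}. The regularity theory of Pacard \cite{Pa} and of Wang and Wei \cite{WW} assumes finite energy and stationarity. We determine what remains of \eqref{eq:cjsx} in the whole supercritical range, without such assumptions.

As in \cite{CJSX}, for $\sigma<1$ we understand \eqref{eq:main} through the extension of \cite{CaS}. Let $X=(x,t)$ and let $\B_R^+$ be the upper half ball in $\R^{n+1}$. We consider
\be\label{eq:ext}
\begin{cases}
\mathrm{div}(t^{1-2\sigma}\nabla U)=0&\mbox{in }\B_2^+,\\
-\kappa_\sigma\lim_{t\to0}t^{1-2\sigma}\pa_tU=K(x)U(x,0)^p&\mbox{on }B_2\setminus\{0\},
\end{cases}
\ee
where $\kappa_\sigma>0$ is the usual normalizing constant. Solutions are nonnegative weak solutions away from the origin, and are continuous there. By Proposition \ref{prop:rep}, the trace $u=U(\cdot,0)$ solves
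\be\label{eq:int}
u(x)=\int_{B_1}G(x-y)K(y)u(y)^p\ud y+h(x)\quad\mbox{in }B_1\setminus\{0\},
\ee
where $G(x)=c_{n,\sigma}|x|^{2\sigma-n}$ is the fundamental solution and $h$ is smooth. We work with \eqref{eq:int}, and only require $K>0$ and $h$ to be locally Lipschitz in $B_1$. No sign is imposed on $h$. A \emph{solution} is a nonnegative $u\in C(B_1\setminus\{0\})$ with $Ku^p\in L^1(B_1)$ that satisfies \eqref{eq:int}. Set
\[
M_q(r)=\Big(\frac1{|B_{2r}\setminus B_r|}\int_{B_{2r}\setminus B_r}u^q\Big)^{1/q},
\]
and let $\lfloor m\rfloor$ be the integer part of $m$.

\begin{thm}\label{thm:a}
Let $p>\frac{n+2\sigma}{n-2\sigma}$ and let $u$ be a solution of \eqref{eq:int}. Then either $u$ extends continuously to the origin, or the following hold for small $r$ and $|x|$, with positive constants depending on $u$ and $q$.
\begin{itemize}
\item[(i)] $r^\beta M_{p+1}(r)$ has a finite positive limit as $r\to0$.
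\item[(ii)] If $m$ is not an integer, then
\[
u(x)\ge c_1|x|^{-\beta},\qquad M_q(r)\le c_2r^{-\beta}\quad\mbox{for every }0<q<\frac{n-\lfloor m\rfloor}{\beta}.
\]
\item[(iii)] If $m<1$, then also $u(x)\le c_2|x|^{-\beta}$.
\end{itemize}
\end{thm}

Note that $m$ equals an integer $k$ exactly when $p=\frac{n-k+2\sigma}{n-k-2\sigma}$. So the lower bound of \cite{CJSX} holds for all but finitely many supercritical exponents. For example, if $n=3$ and $\sigma=1/2$, only $p=3$ is left out.

The same analysis gives the asymptotic profile in case (iii). Put
\[
\Lambda_n(\gamma)=2^{2\sigma}\frac{\Gamma(\frac{n-\gamma}2)\Gamma(\frac{\gamma+2\sigma}2)}{\Gamma(\frac{n-2\sigma-\gamma}2)\Gamma(\frac\gamma2)},
\]
so that $G*|x|^{-\gamma-2\sigma}=\Lambda_n(\gamma)^{-1}|x|^{-\gamma}$ for $0<\operatorname{Re}\gamma<n-2\sigma$.

\begin{thm}\label{thm:b}
If $0<m<1$ and the singularity is not removable, then
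\[
\lim_{x\to0}|x|^\beta u(x)=A:=\big(\Lambda_n(\beta)/K(0)\big)^{1/(p-1)}.
\]
\end{thm}

Each restriction in these theorems is necessary.

\begin{thm}\label{thm:c}
For every $p$ with $m\ge1$ there are $K$, $h$ and a solution $u$ of \eqref{eq:int} with a non-removable singularity such that, as $r\to0$,
\begin{itemize}
\item[(i)] $r^\beta\max_{\pa B_r}u\to\infty$, while $r^\beta\min_{\pa B_r}u$ stays bounded;
\item[(ii)] if $m$ is not an integer, $r^\beta M_q(r)\to\infty$ for every $q\ge(n-\lfloor m\rfloor)/\beta$;
\item[(iii)] if $m$ is an integer, $r^\beta M_q(r)\to0$ for $0<q<p+1$, and $r^\beta M_q(r)\to\infty$ for $q>p+1$.
\end{itemize}
If $\beta<1$, one can take $K\equiv1$. If $\beta\ge1$, one can take $u$ positive in $\R^n$ and solving \eqref{eq:main}.
\end{thm}

Hence the following is a complete description for \eqref{eq:int} with $p$ supercritical. The lower bound in \eqref{eq:cjsx} holds for all singular solutions if and only if $m$ is not an integer. The upper bound and asymptotic radial symmetry each hold for all of them if and only if $m<1$.

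The examples use a nonconstant $K$ or a merely Lipschitz $h$. For $K\equiv1$ and smooth $h$, we do not decide whether the pointwise lower bound holds at integer $m$, or for which $m\ge1$ the pointwise upper bound holds. Theorem \ref{thm:b} does fail at $m=1$ for $K\equiv1$; see the end of Section \ref{sec:sym}.

The first step is to prove that $u\in L^{p+1}$ near the origin. We cut the superlevel sets of a weighted density into intervals along rays, and use the fact that two such intervals attract each other. This sign underlies continuous Steiner symmetrization \cite{Br,CHVY}. Pairs of intervals also appear in recent work on the Lane--Emden conjecture \cite{OAI,Le,LE}, in \cite{LE} along rays. Finite energy allows us to use a variant of the monotonicity formulas of \cite{Pa,DDW}. The use of Marstrand's theorem to exclude defect measures follows \cite{WW}, and the covering argument is that of Cheeger and Naber \cite{CN}. In the examples we prescribe an approximate solution and adjust the data, in the spirit of Taliaferro \cite{Ta}.

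Section \ref{sec:pre} contains preliminary facts, and Section \ref{sec:energy} the finiteness of the energy. Theorems \ref{thm:a}, \ref{thm:b} and \ref{thm:c} are proved in Sections \ref{sec:bd}, \ref{sec:sym} and \ref{sec:ex}, respectively.

\section{Preliminaries}\label{sec:pre}

For $\sigma<1$ we write $G(X)=c_{n,\sigma}|X|^{2\sigma-n}$ and $\mathrm dX_\sigma=\kappa_\sigma t^{1-2\sigma}\mathrm dX$ on $\R^{n+1}_+$. We abbreviate $\B_R^+$ to $\B_R$ and identify $x$ with $(x,0)$. For $\sigma=1$ there is no variable $t$, and $X=x$, $\mathrm dX_\sigma=\mathrm dx$, $\B_R=B_R$. In both cases, the potential $W(X)=\int_{\R^n}G(X-y)f(y)\ud y$ satisfies
\be\label{eq:weak}
\int\nabla W\cdot\nabla\varphi\dX=\int_{\R^n}f\varphi\ud x
\ee
for test functions $\varphi$.

Convolution with $G$ gains $2\sigma$ derivatives locally in H\"older spaces, up to an arbitrarily small loss \cite{Si}. By iteration, a bounded solution of $\varphi=G*(\one_Bb(x,\varphi))+h$ in a ball $B$, with $b$ and $h$ Lipschitz, satisfies interior Lipschitz estimates. In particular, solutions of \eqref{eq:int} are locally Lipschitz away from the origin.

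\begin{prop}\label{prop:rep}
Let $p\ge\frac n{n-2\sigma}$. The trace of a solution of \eqref{eq:ext} solves \eqref{eq:int} with $h\in C^\infty(B_1)$. So does a nonnegative classical solution of \eqref{eq:main} when $\sigma=1$.
\end{prop}

\begin{proof}
Let $\mathcal G(X,y)=G(X-y)-G\big(\frac{|y|}RX-\frac R{|y|}y\big)$ be the Green function of $\B_R$, with $R=3/2$. The function $V_\va=\int_{B_1\setminus B_\va}\mathcal G(\cdot,y)Ku^p\ud y$ is bounded. Apply the maximum principle to $U-V_\va+\delta G$, which is positive near the origin, and let $\delta\to0$. This gives $U\ge V_\va$. Hence $Ku^p\in L^1(B_1)$, and $U-V_0\ge0$ solves the homogeneous problem in $\B_1\setminus\{0\}$.

By B\^ocher's theorem (see \cite[Section 4]{JLX} for $\sigma<1$), such a function equals $cG+H$, where $c\ge0$ and $H$ solves the homogeneous problem in $\B_1$. The trace of $H$ is smooth. Since $u\in L^p(B_1)$ and $G\notin L^p(B_1)$, we have $c=0$.
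\end{proof}

Multiplying $u$ by a cut-off function equal to $1$ near the origin changes only $h$. So in Sections \ref{sec:energy}--\ref{sec:sym} we assume that
\be\label{eq:glob}
u=w+h\quad\mbox{in }\R^n\setminus\{0\},\qquad w=G*f,\qquad f=Ku^p.
\ee
Here $K$, $1/K$ and $h$ are bounded and Lipschitz on $\R^n$. The function $u$ is locally Lipschitz off the origin and is supported in a ball $B_{r_1}$, which we may take as small as we like. Constants may depend on $u,K,h$. Put
\[
\Psi(x,r)=r^\beta\int_{\R^n}(r+|x-y|)^{2\sigma-n}f(y)\ud y.
\]

\begin{lem}\label{lem:mass}
For $x\in\R^n$ and $0<r\le1$ we have $w\ge cr^{-\beta}\Psi(x,r)$ in $B_r(x)$, and $\Psi(x,r)\le C$. In particular, $\int_{B_r(x)}f\le Cr^{m+\beta}$.
\end{lem}

\begin{proof}
The first inequality is immediate. If $cr^{-\beta}\Psi\le2\|h\|_\infty$, then $\Psi\le C$. Otherwise $u\ge\frac c2r^{-\beta}\Psi$ in $B_r(x)$. Inserting this in the definition of $\Psi$ gives $\Psi\ge c'\Psi^p$.
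\end{proof}

\section{Finite energy near a singularity}\label{sec:energy}

Let $\Omega$ be $\mathbb S^{n-1}$ or $\R^{n-1}$, and let $g\ge0$ be a Borel function on $\R\times\Omega$. Assume that for a.e.\ $\theta$, the function $g(\cdot,\theta)$ is locally Lipschitz and the components of $\{g(\cdot,\theta)>\tau\}$, $\tau>0$, are bounded. We call these components \emph{chords} at level $\tau$. A chord $I$ has endpoints $I^-,I^+\in\R\times\Omega$ (left and right), and a midpoint with first coordinate $c_I$.

We integrate over chords by $\int(\cdot)\ud I=\int_0^\infty\int_\Omega\sum_I(\cdot)\ud\theta\ud\tau$. For $\varphi\ge0$, the layer cake formula and the one-dimensional area formula give
\be\label{eq:cake}
\int\Big(\int_I\varphi\ud s\Big)\ud I=\int g\varphi,\qquad\int\varphi(I^+)\ud I\le\int\varphi\,|\pa_sg|.
\ee

\begin{lem}\label{lem:chord}
Let $v(s,\theta)=\int H(s-s',\theta,\theta')g(s',\theta')\ud s'\ud\theta'$. Assume that for $\theta\ne\theta'$ the kernel $H$ is positive, smooth, symmetric in $(\theta,\theta')$, even in $s$, and strictly decreasing for $s>0$. Let $\A_\delta=\{I:c_I>\delta\}$. If $\int_{\A_\delta}(v(I^-)+v(I^+))\ud I<\infty$, then
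\[
\int_{\A_\delta}\big(v(I^-)-v(I^+)\big)\ud I\ge0.
\]
The inequality is strict if $\A_\delta$ and its complement both have positive measure.
\end{lem}

\begin{proof}
Write $v=\int v_J\ud J$, where $v_J(s,\theta)=\int_JH(s-s',\theta,\theta_J)\ud s'$. For chords on different lines, set
\[
\mathcal F(I,J)=v_J(I^-)-v_J(I^+)=-\int_I\int_J\pa_sH(s-s',\theta_I,\theta_J)\ud s'\ud s.
\]
Since $\pa_sH$ is odd in $s$, we have $\mathcal F(I,J)=-\mathcal F(J,I)$. Since $v_J$ is a strictly decreasing function of $|s-c_J|$, we have $\mathcal F(I,J)>0$ when $c_I>c_J$.

By hypothesis, $\mathcal F$ is integrable over the pairs with $I\in\A_\delta$. The pairs in $\A_\delta\times\A_\delta$ contribute zero by antisymmetry. On the remaining pairs $\mathcal F>0$.
\end{proof}

\begin{prop}\label{prop:energy}
If $m>0$, then $u\in L^{p+1}(\R^n)$.
\end{prop}

\begin{proof}
Let $a=\frac{n-2\sigma}2$ and $\gamma=a(p+1)-n>0$. For $x=e^s\theta$, set
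\[
(\tilde u,v,\tilde h)=e^{as}(u,w,h),\qquad g=e^{(n-a)s}f,\qquad\varpi=(e^{\gamma s}/K)^{1/p}.
\]
Then $v$ has the form in Lemma \ref{lem:chord}, with $H=c_{n,\sigma}(2\cosh s-2\theta\cdot\theta')^{-a}$, and
\[
\tilde u=v+\tilde h=g^{1/p}\varpi.
\]
If $r_1$ is small, then $\pa_s\varpi\ge\frac\gamma{2p}\varpi$ on the support of $g$. As $m+\beta-a=m/2>0$, Lemma \ref{lem:mass} gives $\int g=\int|x|^{-a}f<\infty$. So the chords are bounded for a.e.\ $\theta$.

Fix $\delta\in\R$. A chord in $\A_\delta$ has its right endpoint in $\{s>\delta\}$, where $g$ is Lipschitz with bounded support. By \eqref{eq:cake}, $\A_\delta$ has finite measure. For a chord at level $\tau$,
\[
\tilde u(I^+)-\tilde u(I^-)=\tau^{1/p}\int_I\pa_s\varpi\ge\frac\gamma{2p}\,\tau^{1/p}\int_I\varpi.
\]
In particular $\tilde u(I^-)\le\tilde u(I^+)\le C_\delta$ on $\A_\delta$, so Lemma \ref{lem:chord} applies. It yields
\[
\frac\gamma{2p}\int_{\A_\delta}\tau^{1/p}\int_I\varpi\ud s\ud I\le\int_{\A_\delta}\big(\tilde h(I^+)-\tilde h(I^-)\big)\ud I\le\int g\,|\pa_s\tilde h|\le C\int_{\R^n}f.
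\]
As $\delta\to-\infty$, the left side increases to $\frac\gamma{2(p+1)}\int g\tilde u=\frac\gamma{2(p+1)}\int_{\R^n}Ku^{p+1}$.
\end{proof}

Let $W(X)=\int G(X-y)f(y)\ud y$. We now know that $\int fw<\infty$. By \eqref{eq:weak} for truncations of $f$, and by Hardy's inequality,
\be\label{eq:H1}
\int\big(|\nabla W|^2+|X|^{-2}W^2\big)\dX<\infty.
\ee

\section{Upper bound and lower bound near a singularity}\label{sec:bd}

For $x\in\R^n$ and $r>0$, let $W_{x,r}(X)=r^\beta W(x+rX)$. Define $u_{x,r}$ and $h_{x,r}$ in the same way, and put
\[
K_{x,r}=K(x+r\,\cdot),\qquad Z_{x,r}=r\pa_rW_{x,r}=\beta W_{x,r}+X\cdot\nabla W_{x,r},\qquad E(x,r)=r^{-m}\int_{B_r(x)}u^{p+1}.
\]
For a smooth compactly supported $\phi(X)$, even in $t$, let
\[
J_\phi(x,r)=\frac12\int|\nabla W_{x,r}|^2\phi\dX-\frac1{p+1}\int_{\R^n}K_{x,r}u_{x,r}^{p+1}\phi.
\]
Set $c_p=\frac12-\frac1{p+1}$ and $\mathcal L\phi=t^{2\sigma-1}\mathrm{div}(t^{1-2\sigma}\nabla\phi)$, which is bounded. For $\sigma=1$, $\mathcal L=\Delta$. In the next lemma and in \eqref{eq:mono}--\eqref{eq:T2}, we omit the subscripts $x,r$ inside integrals.

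\begin{lem}\label{lem:id}
If $x=0$ or $0\notin x+r\operatorname{supp}\phi$, then for small $r$,
\begin{align}
r\pa_rJ_\phi&=-\int Z\,\nabla W\cdot\nabla\phi\dX+O\Big(r^\beta+r\int u^{p+1}|\phi|\Big),\label{eq:J1}\\
J_\phi&=c_p\int Ku^{p+1}\phi-\frac12\int W\nabla W\cdot\nabla\phi\dX+O(r^\beta)\notag\\
&=c_p\int Ku^{p+1}\phi+\frac14\int W^2\mathcal L\phi\dX+O(r^\beta).\label{eq:J2}
\end{align}
\end{lem}

\begin{proof}
Suppose first that the support avoids the singular point. Test the sum of the equations \eqref{eq:weak} for $W_{x,r}$ and $W_{x,r'}$ with $\phi(W_{x,r}-W_{x,r'})$, divide by $r-r'$, and let $r'\to r$. This gives \eqref{eq:J1}, with error term
\[
-\int\Big(K_{x,r}u_{x,r}^p\,r\pa_rh_{x,r}+\frac{r\pa_rK_{x,r}}{p+1}u_{x,r}^{p+1}\Big)\phi.
\]
Lemma \ref{lem:mass} bounds this term as stated.

If $x=0$, cut $\phi$ off in $\B_\va$ and integrate in $r$ over a compact interval. The extra term is at most $C\int_{\B_{C\va}}(|\nabla W|^2+|X|^{-2}W^2)\dX$, which tends to zero by \eqref{eq:H1}. Testing with $\phi W_{x,r}$ gives \eqref{eq:J2}.
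\end{proof}

From now on $\phi$ is radial, equal to $1$ on $\B_1$, zero outside $\B_2$, and $\psi=-\phi'(|X|)/|X|$ is positive for $1<|X|<2$. Call $(x,r)$ \emph{admissible} if $x=0$ or $r\le|x|/4$. Put
\[
\Theta(x,r)=J_\phi(x,r)+\frac\beta2\int\psi W_{x,r}^2\dX,\qquad D(x,r)=\int\psi Z_{x,r}^2\dX.
\]
Since $\nabla W\cdot\nabla\phi=-\psi(Z-\beta W)$, for admissible pairs we obtain
\begin{align}
r\pa_r\Theta&=D+O\big(r^\beta+rE(x,2r)\big),\label{eq:mono}\\
\Theta&=c_p\int Ku^{p+1}\phi+O\Big(r^\beta+\int_{\B_2}W^2\dX\Big),\label{eq:T1}\\
\Theta&=c_p\int Ku^{p+1}\phi+\frac12\int\psi WZ\dX+O(r^\beta).\label{eq:T2}
\end{align}

\begin{lem}\label{lem:L2}
For $0<\va<1$ and small $r$,
\[
\int_{\B_2}W_{x,r}^2\dX\le C\va^2\big(E(x,3r)+1\big)+C_\va\Psi(x,r)^2.
\]
\end{lem}

\begin{proof}
Split $G$ into $G_\va=G\one_{\{|X|<\va\}}$ and the rest. On $\B_2$, the rest contributes at most $C_\va\Psi(x,r)$ to $W_{x,r}$. One of $|X-y|$ and $|X-y'|$ is at least $|y-y'|/2$, and $\int G_\va\dX=C\va^2$. Hence
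\[
\int G_\va(X-y)G_\va(X-y')\dX\le C\va^2G(y-y').
\]
So the part coming from $G_\va$ has squared norm at most $C\va^2r^{-m}\int_{B_{3r}(x)}fw$. Finally, $w\le u+C$.
\end{proof}

\begin{prop}\label{prop:morrey}
We have $E(x,r)\le C$ for all $x$ and $r\le1$. For admissible $(x,R)$ with $R$ small,
\be\label{eq:diss}
|\Theta(x,R)|+\int_0^RD(x,r)\frac{\mathrm dr}r\le C.
\ee
\end{prop}

\begin{proof}
Let $(x,R)$ be admissible, fix $r<R$, and let $S=\sup_{r\le s\le3R}E(x,s)<\infty$. By \eqref{eq:T1} and Lemmas \ref{lem:mass} and \ref{lem:L2},
\[
E(x,s)\le C\Theta(x,s)+\tfrac14E(x,3s)+C\quad(s\le R),\qquad\Theta(x,R)\le CE(x,3R)+C.
\]
By \eqref{eq:mono}, $\Theta(x,s)\le\Theta(x,R)+CRS+C$ for $r\le s\le R$. Therefore
\[
S\le CE(x,3R)+C+(\tfrac14+CR)S.
\]
For small $R$ this gives $S\le CE(x,3R)+C$, uniformly in $r$.

Apply this first with $x=0$, using Proposition \ref{prop:energy}. Then apply it with $x$ small and $R=|x|/4$, using $E(x,3R)\le CE(0,2|x|)$. The cases $r\ge|x|/4$ follow from the bound at the origin, and $u$ is bounded away from the origin. This proves the bound on $E$. Now \eqref{eq:diss} follows from \eqref{eq:T1} and \eqref{eq:mono}.
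\end{proof}

Thus the error in \eqref{eq:mono} is $O(r^\alpha)$, with $\alpha=\min(1,\beta)$. By Lemma \ref{lem:L2} and \eqref{eq:weak}, the functions $W_{x,r}$ are bounded in $W^{1,2}(\B_R,\mathrm dX_\sigma)$ for each fixed $R$, uniformly for small $r$.

\begin{lem}\label{lem:eps}
There are $\va_0,r_0>0$ with the following property. If $r\le\min(|x|/8,r_0)$ and $u(x)\ge(2/r)^\beta$, then $E(x,3r)\ge\va_0$.
\end{lem}

\begin{proof}
Let $\bar x$ maximize $(r-|\cdot-x|)^\beta u$ over $\overline{B_r(x)}$, and put $\lda=u(\bar x)^{-1/\beta}$. Then $\lda\le r/2$, $u_{\bar x,\lda}(0)=1$, and $u_{\bar x,\lda}\le2^\beta$ in $B_1$. Since $\Psi\le C$, the potential $W_{\bar x,\lda}$ has a uniform modulus of continuity in $\B_{1/2}$. Also $|h_{\bar x,\lda}|\le1/4$ if $r_0$ is small. Hence $\frac12\le W_{\bar x,\lda}\le\frac32$ in $\B_{2c}$, for a fixed $c>0$.

It follows that $\mathcal N(s)=(\int\psi W_{\bar x,s}^2\dX)^{1/2}$ is comparable to $(s/\lda)^\beta$ for $s\le c\lda$. As $|s\mathcal N'(s)|\le D(\bar x,s)^{1/2}$, we get $\int_0^\lda D(\bar x,s)\frac{\mathrm ds}s\ge c'>0$. By \eqref{eq:T1}, $\Theta(\bar x,0^+)=0$. So \eqref{eq:mono} gives $\Theta(\bar x,r)\ge c'-Cr^\alpha$.

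On the other hand, Lemma \ref{lem:mass} and H\"older's inequality give $\Psi(\bar x,r)\le CE(x,3r)^{1/(p+1)}+Cr^\beta$. By \eqref{eq:T1} and Lemma \ref{lem:L2},
\[
\Theta(\bar x,r)\le C\va^2+C_\va\big(E(x,3r)+E(x,3r)^{2/(p+1)}+r^\beta\big).
\]
Choose first $\va$, and then $r_0$ and $\va_0$, small.
\end{proof}

\begin{lem}\label{lem:blow}
Let $x_j\to0$ and $r_j\to0$, and write $u_j=u_{x_j,r_j}$, $W_j=W_{x_j,r_j}$. Along a subsequence,
\[
u_j\to u_\infty\mbox{ in }L^p_{loc},\qquad W_j\to W_\infty\mbox{ in }L^2_{loc}(\mathrm dX_\sigma),\qquad u_j^{p+1}\mathrm dy\rightharpoonup\mu.
\]
Here $W_\infty$ is the potential of $K(0)u_\infty^p$, its trace is $u_\infty$, and $\mu(B_s(y))\le Cs^m$ for all $y$ and $s$.

Let $y_j\to y_0$, and suppose that either $x_j=y_j=0$ or $r_j/|x_j|\to0$. If for some $\delta_j\to0$,
\be\label{eq:small}
\int_{\delta_jr_j}^{r_j/\delta_j}D(x_j+r_jy_j,s)\frac{\mathrm ds}s\to0,
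\ee
then $u_\infty$ is homogeneous of degree $-\beta$ about $y_0$. Moreover $\mu(y_0+sS)=s^m\mu(y_0+S)$ for all $s>0$ and Borel sets $S$.
\end{lem}

\begin{proof}
The densities $u_j^p$ are bounded in $L^{(p+1)/p}_{loc}$. By Lemma \ref{lem:mass}, $\limsup_j\int_{|y|>R}|y|^{2\sigma-n}u_j^p\le CR^{-\beta}$. The splitting in Lemma \ref{lem:L2} then gives convergence of $W_j$ in $L^2_{loc}$ and of $u_j$ in $L^1_{loc}$. Interpolation with the $L^{p+1}$ bound gives convergence in $L^p_{loc}$, and the first assertions follow.

For the second part, translate so that $y_j=0$. A change of variables shows that \eqref{eq:small} forces $Z_{x_j,r_j}\to0$ in $L^2_{loc}$ away from the origin. Thus $W_\infty$ is homogeneous. For any test function $\varphi$ supported away from the origin, \eqref{eq:J1} gives $J_\varphi(x_j,sr_j)-J_\varphi(x_j,r_j)\to0$. By \eqref{eq:J2} and the homogeneity of $W_\infty$, this says that $s^{-m}\int\varphi(y/s)\ud\mu=\int\varphi\ud\mu$. Finally, $\mu$ has no atoms.
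\end{proof}

By \eqref{eq:diss}, condition \eqref{eq:small} always holds when $x_j=y_j=0$. We call the resulting pairs $(u_\infty,\mu)$ \emph{tangent pairs}.

\begin{prop}\label{prop:density}
The limit $E_0=\lim_{r\to0}E(0,r)$ exists. If $E_0=0$, then $u$ extends continuously to the origin.
\end{prop}

\begin{proof}
By \eqref{eq:mono} and \eqref{eq:diss}, $\Theta(0,0^+)$ exists. By \eqref{eq:T2}, it equals $c_pK(0)\int\phi\ud\mu$ for every tangent pair. By homogeneity, this is a fixed positive multiple of $\mu(B_1)$, and $\mu(\pa B_1)=0$. Hence $E_0$ exists and equals $\mu(B_1)$.

Suppose $E_0=0$. Lemma \ref{lem:eps} with $r=|x|/8$ shows that $|x|^\beta u$ is bounded. So $u_{0,r}$ is equicontinuous on annuli, and $|x|^\beta u\to0$. Thus for every $\delta>0$,
\[
f\le\delta|x|^{-2\sigma}u+C_\delta\one_{B_1}.
\]
Fix $0<\gamma<\min(\beta,2\sigma/p)$, and let $S_\va=\sup u/(|x|^{-\gamma}+\va|x|^{-\beta})<\infty$. Equation \eqref{eq:glob} gives $S_\va\le C\delta S_\va+C_\delta'$, with $C$ independent of $\va$ and $\delta$. Taking $\delta$ small and letting $\va\to0$, we get $u\le C|x|^{-\gamma}$. Then $f\in L^q$ for some $q>n/(2\sigma)$, and $w$ is continuous.
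\end{proof}

\begin{prop}\label{prop:low}
If $E_0>0$ and $m$ is not an integer, then $u\ge c_1|x|^{-\beta}$ near the origin.
\end{prop}

\begin{proof}
By Lemma \ref{lem:mass}, it suffices to show that $\liminf_{r\to0}\Psi(0,r)>0$. Suppose $\Psi(0,r_j)\to0$. A corresponding tangent pair has $u_\infty=0$ in $B_1$, and hence everywhere. So $W_\infty=0$, while $\mu\neq0$.

Let $y\ne0$. Apply \eqref{eq:mono} and \eqref{eq:T1} at the points $r_jy$, and pass to the limit. Then $s^{-m}\int\phi((\cdot-y)/s)\ud\mu$ is nondecreasing for $s<|y|/4$. The same argument applies to radial nonincreasing cut-offs that approximate $\one_{B_1}$. Thus $s^{-m}\mu(B_s(y))$ is nondecreasing, and it has a finite limit as $s\to0$.

If this limit is zero, Lemma \ref{lem:eps} shows that $u_j$ is uniformly bounded near $y$. Since $u_j\to0$ in $L^p_{loc}$, $\mu$ then vanishes near $y$. So the limit is positive and finite $\mu$-almost everywhere. By Marstrand's theorem \cite[Theorem 14.10]{Ma}, a nonzero Radon measure has this property only if $m$ is an integer. This is a contradiction.
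\end{proof}

\begin{prop}\label{prop:up}
Let $k=\lfloor m\rfloor$. Then $M_q(R)\le C_qR^{-\beta}$ for small $R$ and all $0<q<(n-k)/\beta$. If $m<1$, then $u\le C|x|^{-\beta}$.
\end{prop}

\begin{proof}
Suppose first that $m<1$ and $|x_j|^\beta u(x_j)\to\infty$. Take a tangent pair along $r_j=|x_j|$, with $x_j/r_j\to\theta$. Lemma \ref{lem:eps} gives $\mu(B_s(\theta))\ge cs^m$ for all small $s$. By homogeneity, the same holds at each point of the segment from $\theta$ to $2\theta$. Summing over $c/s$ disjoint balls, we get $\mu(B_3)\ge cs^{m-1}\to\infty$, which is impossible.

For general $m$, let $S=\{R\le|x|\le2R:u(x)\ge(2/\rho)^\beta\}$, and fix $\eta\in(0,1/2)$.

\medskip
\emph{Claim.} There is $\delta\in(0,1/8)$ with the following property. If $R\le\delta$, $\rho\le r\le\delta^2R$, and $B$ is a ball of radius $r$, then the points $x\in S\cap B$ that satisfy
\be\label{eq:good}
\int_{\delta r}^{r/\delta}D(x,s)\frac{\mathrm ds}s\le\delta
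\ee
lie within distance $\eta r$ of an affine $k$-plane.
\medskip

If not, then along a sequence $\delta_j\to0$ we find $k+2$ such points, each at distance at least $\eta r_j$ from the affine span of the preceding ones. Apply Lemma \ref{lem:blow} at the first point. The limit measure $\mu$ is nonzero by Lemma \ref{lem:eps}, and it is homogeneous about $k+2$ affinely independent points.

A dilation by $s$ about one point, followed by a dilation by $1/s$ about another, is a translation. So $\mu$ is invariant under a $(k+1)$-dimensional space of translations. Then $\mu(B_s)\ge cs^{k+1}$ for large $s$, which contradicts $m<k+1$. This proves the claim.

Let $R\le\delta$ and $s_i=\eta^i\delta^2R$, and suppose $s_{l+1}<\rho\le s_l$ with $l\ge0$. By \eqref{eq:diss}, for each $x\in S$, condition \eqref{eq:good} fails for at most $Q=Q(\eta)$ of the radii $s_0,\dots,s_l$. Divide $S$ into at most $(l+2)^Q$ classes, according to the set of these exceptional radii.

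Each class is covered by $C_\eta$ balls of radius $s_0$. In passing from $s_i$ to $s_{i+1}$, the number of balls needed is multiplied by at most $C_n\eta^{-k}$ if $s_i$ is not exceptional, and by at most $C_n\eta^{-n}$ if it is. Therefore
\[
|S|\le C_\eta(l+2)^Q(C_n\eta^{-k})^{l+1}s_{l+1}^n.
\]
Given $\va>0$, a small choice of $\eta$ yields $|S|\le C_\va R^n(\rho/R)^{n-k-\va}$. This is trivial for $\rho>s_0$. Integrating the distribution function proves the bound on $M_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:a}]
If the singularity is not removable, then $E_0>0$ by Proposition \ref{prop:density}, and $r^{-m}\int_{B_{2r}\setminus B_r}u^{p+1}\to(2^m-1)E_0$. This is (i). Parts (ii) and (iii) are Propositions \ref{prop:low} and \ref{prop:up}.
\end{proof}

\section{Asymptotical radial symmetry}\label{sec:sym}

\begin{proof}[Proof of Theorem \ref{thm:b}]
By Theorem \ref{thm:a}, along any $r_j\to0$ a subsequence of $u_{0,r_j}$ converges locally uniformly in $\R^n\setminus\{0\}$. The limit has the form $v=|x|^{-\beta}\omega(x/|x|)$, with $\omega$ positive and Lipschitz. It satisfies $v=G*g$, where $g=K(0)v^p$.

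Fix a unit vector $e$. Consider the chords of $g$ on lines parallel to $e$, with $s=x\cdot e$ and $H=G$. Every chord has $v(I^-)=v(I^+)$. For $\delta>0$, \eqref{eq:cake} gives
\[
\int_{\A_\delta}v(I^+)\ud I\le\int_{\{x\cdot e>\delta\}}v|\nabla g|\le C\int_\delta^\infty r^{m-2}\ud r<\infty,
\]
because $m<1$. So Lemma \ref{lem:chord} applies, and equality holds in it.

The chords at high levels lie in $B_\delta$, so the complement of $\A_\delta$ has positive measure. Therefore $\A_\delta$ is null. The same is true for $-e$, and so almost every chord has $c_I=0$. By \eqref{eq:cake}, $g$ is even in $x\cdot e$. Since $e$ is arbitrary, $\omega$ is constant, and the equation gives $\omega=A$.
\end{proof}

When $m=1$ and $K\equiv1$, the conclusion fails. For $u=|x|^{-\beta}\omega$, the equation $u=G*u^p$ becomes an integral equation on $\mathbb S^{n-1}$ with kernel
\[
c_{n,\sigma}\int_\R\cosh\frac s2\,\Big(4\sinh^2\frac s2+|\theta-\theta'|^2\Big)^{-\beta-\frac12}\ud s=c\,|\theta-\theta'|^{-2\beta}.
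\]
Since $\beta(p+1)=n-1$, this equation is conformally invariant. Hence $A(\sqrt{1+|b|^2}\,|x|+b\cdot x)^{-\beta}$ is a solution for every $b\in\R^n$.

\section{Examples}\label{sec:ex}

Let $k=\lfloor m\rfloor\ge1$ and $d=n-k$, and write $x=(y,z)\in\R^d\times\R^k$. Then $d-2\sigma-2\beta=m-k\in[0,1)$, and $2\sigma<\beta p<d$. The function $G_d(y)=\int G(y,z)\ud z$ is the fundamental solution in $\R^d$.

We will glue together rescaled copies of a radial entire solution in $\R^d$. Such solutions are known; see \cite{ACGW}. We include a proof, since we need a rate at infinity and must allow $d=1$.

\begin{lem}\label{lem:V}
There are a smooth positive radial solution of $V=G_d*V^p$ and constants $A_0\ge0$, $\va>0$ such that
\[
|\nabla^i(V-A_0|y|^{-\beta})|\le C|y|^{-\beta-\va-i}\quad\mbox{for }|y|\ge1,\ 0\le i\le4.
\]
If $m>k$, then $A_0>0$. If $m=k$, then $A_0=0$ and $V=c(1+|y|^2)^{-\beta}$.
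\end{lem}

\begin{proof}
If $m=k$, take the standard bubble. Let $m>k$, so that $\frac{d-2\sigma}2>\frac d{p+1}$.

\emph{Step 1: existence.} Consider the continuous, radial, nonincreasing functions $0\le V\le1$ on $\overline B_R\subset\R^d$. Apply Schauder's theorem to the map $V\mapsto(1+w-w(0))_+$, where $w=G_d*(V^p\one_{B_R})$. We get a fixed point $V_R=(w+\tau_R)_+$ with $V_R(0)=1$.

Suppose that $V_R$ vanishes on $\pa B_R$. Then $\tau_R<0$, and $g=V_R^p\one_{B_R}$ is in $C^1_c(\R^d)$. Pohozaev's identity gives
\[
\frac d{p+1}\int V_R^{p+1}=-\int g\,y\cdot\nabla w=\frac{d-2\sigma}2\int gw\ge\frac{d-2\sigma}2\int V_R^{p+1},
\]
a contradiction. So $V_R=w+\tau_R>0$ on $\overline B_R$.

Write $V_R^p\one_{B_R}=\int_{(0,R]}\one_{B_s}\ud\nu(s)$ with $\nu\ge0$. The potential $w_s=G_d*\one_{B_s}$ is strictly decreasing. By scaling, $w_s(r)-w_s(R)\ge cs^{2\sigma}$ whenever $r\le s\le R$ and $r\le R/4$. Hence
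\[
V_R(r)\ge w(r)-w(R)\ge cr^{2\sigma}V_R(r)^p\quad\mbox{for }r\le R/4.
\]
Thus $V_R\le C|y|^{-\beta}$ and $|\tau_R|\le CR^{-\beta}$. Letting $R\to\infty$, we obtain a smooth positive solution $V\le C|y|^{-\beta}$.

\emph{Step 2: the limit at infinity.} Formulas \eqref{eq:mono} and \eqref{eq:T1} hold for $V$ in $\R^d$, for all $r$, without the errors caused by $K$ and $h$. So $\Theta(0,r)$ increases from $0$ to a finite limit. The limit is positive, since $V$ is not homogeneous. Every limit of $r^\beta V(r\,\cdot)$ as $r\to\infty$ is therefore a nonzero homogeneous radial solution. Hence $|y|^\beta V\to A_0=\Lambda_d(\beta)^{1/(p-1)}$.

\emph{Step 3: the rate.} The function $\varphi(s)=e^{\beta s}V(e^s)/A_0-1$ is bounded and tends to $0$ at $+\infty$. It satisfies $1+\varphi=P*(1+\varphi)^p$ on $\R$. Here $P$ is a probability density with exponential tails, and $\widehat P(\xi)=\Lambda_d(\beta)/\Lambda_d(\beta-i\xi)$.

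With $b=\frac{d-2\sigma}2$ and $\zeta=\frac{m-k}2+i\xi$, the product formula for the Gamma function gives
\[
\Lambda_d(\beta-i\xi)=\Lambda_d(b)\prod_{j\ge0}\frac{1-\zeta^2/(b+2j)^2}{1-\zeta^2/(b+2j+2\sigma)^2}.
\]
For $\xi>0$, the angle $\vartheta(c)=-\arg(1-\zeta^2/c^2)$ lies in $(0,\pi)$ and decreases strictly in $c>0$. Since $\sigma\le1$,
\[
0<\sum_j\big(\vartheta(b+2j)-\vartheta(b+2j+2\sigma)\big)\le\vartheta(b)<\pi.
\]
So $\widehat P(\xi)$ is not real for $\xi\ne0$, and $1-p\widehat P$ has no real zeros. By Wiener's lemma, $\|g\|_\infty\le C\|g-pP*g\|_\infty$ for all bounded $g$.

Apply this to $g=\omega\varphi$, where $\omega=e^{\va\min(s,T)}$, and use $|\varphi-pP*\varphi|\le CP*\varphi^2$. For small $\va$, we get
\[
\|\omega\varphi\|_\infty\le C\va\|\omega\varphi\|_\infty+C\|\omega\varphi^2\|_\infty\le\tfrac12\|\omega\varphi\|_\infty+C',
\]
uniformly in $T$. This is the case $i=0$. Interior estimates and interpolation give the other cases, with a smaller $\va$.
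\end{proof}

For a large even integer $N$, define
\[
\lda=|z|^N,\qquad\rho=|y|+\lda,\qquad v=\lda^{-\beta}V(y/\lda),\qquad F=v^p,
\]
with $v=A_0|y|^{-\beta}$ on $\{z=0\}$. We have $v\le C\rho^{-\beta}$, and $|\nabla v|\le C\rho^{-\beta-1}$ in $B_1$. Also $v\ge c\rho^{-\beta}$, everywhere if $m>k$, and on each set $\{|y|\le L\lda\}$ if $m=k$. On $B_3$ the function $\rho$ is Lipschitz. So for $x\in B_1$ it is comparable to $\rho(x)$ in $B_{2c\rho(x)}(x)$, for a fixed $c>0$.

\begin{lem}\label{lem:err}
If $N$ is large, then $\E=G*F-v$ satisfies, in $B_1\setminus\{0\}$,
\[
|\E|\le C(1+\rho^{2-\beta-3/N}),\qquad|\nabla\E|\le C(1+\rho^{1-\beta-3/N}).
\]
\end{lem}

\begin{proof}
The operator $\lda\pa_\lda$ annihilates the homogeneous part of $F$. By Lemma \ref{lem:V}, for $j\ge1$ and $i+j\le3$,
\[
|\nabla_y^i\nabla_z^jF|\le C|z|^{-j}(\lda/\rho)^\va\rho^{-\beta p-i}\le C\rho^{-\beta p-i-j/N},
\]
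provided $3/N<\va$. In particular, $F$ is $C^3$ across $\{z=0,\ y\ne0\}$. We also take $\beta p+3/N<d$.

Write $G=\sum_{r\in2^{\mathbb Z}}G_r$, where $G_r$ is smooth, radial, supported in $\{r/2\le|x|\le2r\}$, and $|G_r|+r|\nabla G_r|\le Cr^{2\sigma-n}$. Since $v(\cdot,z)=G_d*F(\cdot,z)$, we have $\E=\sum\E_r$, with
\[
\E_r(x)=\frac12\int G_r(x')\big[F(y-y',z+z')+F(y-y',z-z')-2F(y-y',z)\big]\ud x'.
\]
For $r\le1$, estimate the bracket by Taylor's formula. For $r>c\rho$, put $y$-derivatives on $G_r$ and use $\rho(y,z)\ge|y|$. This gives
\[
\begin{aligned}
|\E_r|+\rho|\nabla\E_r|&\le Cr^{2+2\sigma}\rho^{-\beta p-2/N}&&\mbox{if }r\le c\rho,\\
|\E_r|+r|\nabla\E_r|&\le Cr^{2-\beta-2/N}&&\mbox{if }c\rho<r\le1,\\
|\E_r|+|\nabla\E_r|&\le Cr^{-\beta}&&\mbox{if }r>1.
\end{aligned}
\]
Summing over $r$, and using $\beta p=\beta+2\sigma$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:c}]
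We first construct a solution that satisfies, near the origin,
\be\label{eq:close}
|u-v|\le C\rho^{1-\beta}.
\ee

\emph{Case 1: $\beta<1$.} If $3/N<1-\beta$, then $\E$ is Lipschitz in $B_1$. So $u=v$ solves \eqref{eq:int} with $K\equiv1$ and $h=G*(F\one_{\R^n\setminus B_1})-\E$.

\medskip
In the remaining cases $\beta\ge1$, and Lemma \ref{lem:err} gives
\be\label{eq:err2}
|\E|+\rho|\nabla\E|\le C\rho^{1-\beta}.
\ee
It suffices to find $u=G*g$ with $g\ge0$, such that $K=g/u^p$ is positive and Lipschitz near the origin. A dilation then gives a positive solution of \eqref{eq:main} and of \eqref{eq:int}.

\medskip
\emph{Case 2: $\beta\ge1$ and $m>k$.} Take $u=G*F=v+\E$. Since $v\ge c\rho^{-\beta}$, \eqref{eq:err2} gives $|\E/v|\le C\rho$ and $|\nabla(\E/v)|\le C$. So $K=(1+\E/v)^{-p}$ is as required.

\medskip
\emph{Case 3: $\beta\ge1$ and $m=k$.} Let $\chi=\chi_0(|y|/(L\lda))$, where $\chi_0$ is a cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We solve
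\be\label{eq:fix}
\varphi=\E+G*\big[\one_{B_R}(1-\chi)\big((v+\varphi)_+^p-v^p\big)\big]
\ee
in the set $\{|\varphi|\le M\rho^{1-\beta}\mbox{ in }B_R\}$, where $M=1+2\sup_{B_1}\rho^{\beta-1}|\E|$. On this set, the Lipschitz constant in $\varphi$ of the bracket is at most
\[
\ell=C\one_{B_R}\big(L^{-\sigma}(\lda/\rho)^\sigma+(M\rho)^{p-1}\big)\rho^{-2\sigma}.
\]
Here we used $v\le C(\lda/\rho)^\beta\rho^{-\beta}$, and $\lda/\rho\le1/L$ where $\chi<1$. We claim that
\be\label{eq:contr}
G*(\ell\rho^{1-\beta})\le\tfrac12\rho^{1-\beta}\quad\mbox{in }B_R,
\ee
if $L$ is large and $R$ is small.

For $0<s<d-2\sigma=2\beta$, we have
\be\label{eq:pot}
G*(\one_{B_1}\rho^{-2\sigma-s})\le C\rho^{-s}\quad\mbox{in }B_1.
\ee
Indeed, $\rho$ is comparable to $\rho(x)$ in $B_{c\rho(x)}(x)$, and $\int_{B_r(x)}|y'|^{-2\sigma-s}\ud x'\le Cr^{n-2\sigma-s}$ for every $r$. Taking $s=\beta-1$ proves \eqref{eq:contr} when $\beta>1$.

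When $\beta=1$, the second term of $\ell$ is a constant on $B_R$, so its potential is $O(R^{2\sigma})$. It remains to bound $G*(\one_{B_1}\lda^\sigma\rho^{-3\sigma})$. On $\{|x'|\le2|x|\}$ we have $\lda(z')\le C\rho(x)$, and we use \eqref{eq:pot} with $s=\sigma$. The rest is at most
\[
C\int_{B_1}|x'|^{2\sigma-n+N\sigma}|y'|^{-3\sigma}\ud x'<\infty.
\]
This proves \eqref{eq:contr}, and the contraction principle solves \eqref{eq:fix}.

Extend $\varphi$ to $\R^n$ by \eqref{eq:fix}, and set $u=v+\varphi$. Then $u=G*g$, where $g=\chi v^p+(1-\chi)u_+^p$ in $B_R$ and $g=v^p$ elsewhere. So $u>0$, and near the origin
\[
K=1+\chi\big((1+\varphi/v)^{-p}-1\big).
\]
On $\{|y|\le3L\lda\}$, the function $v$ is comparable to $\rho^{-\beta}$, and $|\varphi/v|\le C\rho$, $|\nabla\chi|\le C/\rho$.

At a point $x$ of this set near the origin, rescale \eqref{eq:fix} to the bounded function $\rho(x)^{\beta-1}\varphi(x+\rho(x)\,\cdot)$ on $B_c$. The rescaled nonlinearity is uniformly Lipschitz. So are the rescaled $\E$, by \eqref{eq:err2}, and the contribution from outside $B_c$ on $B_{c/2}$, by \eqref{eq:contr}. The interior estimate of Section \ref{sec:pre} gives $|\nabla\varphi|\le C\rho^{-\beta}$. Thus $K$ is Lipschitz near the origin, and $K(0)=1$.

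\medskip
\emph{The blow up rates.} By \eqref{eq:close}, $u\le C|x|^{-\beta}$ on $\{z=0\}$, and $u\ge c|x|^{-N\beta}$ on $\{y=0\}$. This proves (i).

If $m>k$, then $u\ge c\rho^{-\beta}$ near the origin. For $q=d/\beta$, this gives
\[
r^{\beta q}M_q(r)^q\ge c\int_{|y|\le r/2}(|y|+Cr^N)^{-d}\ud y\to\infty.
\]
Since $M_q$ increases with $q$, (ii) follows.

If $m=k$, then $p+1=d/\beta$. For $q>p+1$, integration over $\{|y|\le\lda\}$ gives
\[
r^{\beta q}M_q(r)^q\ge cr^{(N-1)(d-\beta q)}\to\infty.
\]
For $q<p+1$, the functions $r^\beta u(r\,\cdot)$ tend to zero almost everywhere, and they are dominated by $C|y|^{-\beta}\in L^q(B_2)$. This proves (iii).
\end{proof}

\end{document}
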